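\documentclass[11pt,a4paper]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\esup}{\operatorname*{ess\,sup}}
\newcommand{\einf}{\operatorname*{ess\,inf}}
\newcommand{\eosc}{\operatorname*{ess\,osc}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\normalsize Stability of the elliptic Harnack inequality for non-reversible convex energies on manifolds and graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
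For a convex energy $\int\Phi(x,\nabla f)$ on a complete non-compact manifold or on the cable system of an infinite graph, with growth between two powers larger than one, we prove that the elliptic Harnack inequality for harmonic functions of constant sign is stable under bounded perturbations. The integrand need be neither even nor homogeneous, and nothing is assumed about volume growth or capacities. We show that the Harnack inequality is equivalent to metric doubling together with two inequalities for directed conductances, and also to the Harnack inequality for all quasiminimizers.
\end{abstract}

\section{Introduction}

By Moser's theorem \cite{Mos61}, the elliptic Harnack inequality (EHI) survives when the Dirichlet integral on $\mathbb{R}^n$ is replaced by a comparable quadratic energy. Whether this is so on every space satisfying EHI was a long-standing question. Bass \cite{Bas13} answered it for graphs under volume and capacity hypotheses. Barlow and Murugan \cite{BM18} then proved
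\begin{equation}\label{eq_stab}
\text{EHI for }\E\quad\text{and}\quad\E'\asymp\E\quad\Rightarrow\quad\text{EHI for }\E'
\end{equation}
for strongly local Dirichlet forms on geodesic spaces, under only local regularity assumptions; see also \cite{BCM20}. They compare capacities by means of the symmetric Green function, and construct a doubling measure for which Poincar\'e and cutoff Sobolev inequalities hold.

The question (\ref{eq_stab}) can be asked for any convex energy, with minimizers as harmonic functions. Many \emph{sufficient} conditions for nonlinear Harnack inequalities are known; see \cite{DT84,KS01} for power growth and \cite{Lie91,BaCM15,HHT17} for Orlicz, double phase and generalized Orlicz growth. The nonlinear result closest to (\ref{eq_stab}) that we know in the literature is due to Yang \cite{Yan26}. For $p$-energies, under volume doubling and some further hypotheses, he characterizes the conjunction of EHI and two-sided capacity bounds by Poincar\'e and cutoff Sobolev inequalities.

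These stability results concern energies with $\E(\lambda f)=|\lambda|^p\E(f)$. This identity contains two assumptions. Homogeneity fails for Orlicz energies and for resistors that do not obey a power law. Reversibility, $\E(-f)=\E(f)$, fails for general Finsler metrics \cite{OS09} and for resistors that conduct better in one direction than in the other. Without reversibility, the energies of two functions do not control the energy of their difference. Moreover, the comparison of conductances between nearby balls, which is a basic consequence of EHI in the linear theory \cite{Bar05}, becomes false; see Remark \ref{rmk_main}.

In this paper we prove (\ref{eq_stab}) with neither assumption. We introduce a two-phase inequality TP and a spreading inequality SP. Both bound the directed conductance of a level set of a function by the energy of that function, and both are evidently stable. We show that
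$$\text{EHI}\Leftrightarrow\text{MD}+\text{TP}+\text{SP},$$
where MD is metric doubling.

The proof uses no Green function and no auxiliary measure. Its main tool is that the average of $k$ functions whose gradients live on disjoint layers has energy smaller by a factor $k^{1-p}$. For necessity, we combine this with harmonic replacement, which was used to pass from Harnack to Poincar\'e inequalities by Elenius and Kinnunen \cite{EK26} and by Yang \cite{Yan26}. The idea of proving MD by counting separated points near a sphere is from \cite{BM18}. For sufficiency, we follow the outline of De Giorgi's method \cite{DG57,DT84}, with conductances in place of measures and with averaging over layers in place of the Sobolev and isoperimetric inequalities. The last passage, from oscillation decay and expansion of positivity to the Harnack inequality, is the argument of \cite{DiB89}.

Here is the precise setting. Let $X$ be a complete connected non-compact Riemannian manifold, or the cable system of an infinite connected locally finite graph, obtained by replacing each edge with an oriented unit interval. Let $d$ be the geodesic distance and $m$ the volume or length measure. Balls $B=B(x,r)$ are open, connected and relatively compact, and $\lambda B=B(x,\lambda r)$. Put $\W=W^{1,1}_{\mathrm{loc}}(X)$. Equalities and inequalities between functions on a set are meant $m$-a.e. We write $\vee,\wedge$ for maximum and minimum, $a_+=a\vee0$ and $a_-=(-a)_+$.

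An \emph{integrand} is a function $\Phi(x,\xi)\in[0,\infty)$ of $x\in X$ and $\xi\in T_xX$ which is measurable in $x$, convex in $\xi$, zero exactly when $\xi=0$, and has the following two properties. There are $1<p\le q<\infty$ and $L\ge1$ with
\begin{equation}\label{eq_growth}
L^{-1}\theta^q\Phi(x,\xi)\le\Phi(x,\theta\xi)\le L\theta^p\Phi(x,\xi)\quad\text{for all }\theta\in[0,1].
\end{equation}
For each $T>0$, the functions
\begin{equation}\label{eq_loc}
\sup_{|\xi|\le T}\Phi(\cdot,\xi)\quad\text{and}\quad b_T=\sup_\xi\big(T|\xi|-\Phi(\cdot,\xi)\big)\quad\text{are locally integrable}.
\end{equation}
Condition (\ref{eq_loc}) is qualitative and enters none of our constants. No relation between $\Phi(x,\xi)$ and $\Phi(x,-\xi)$ is assumed. The energy of $f$ on a measurable set $S$ is
$$\E(f;S)=\int_S\Phi(x,\nabla f)\,\mathrm{d}m.$$

Let $U$ be open and $Q\ge1$. Let $u\in W^{1,1}_{\mathrm{loc}}(U)$ be locally bounded and of locally finite energy. Following \cite{GG84}, we call $u$ a \emph{$Q$-quasiminimizer} in $U$ if
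$$\E(u;\{u\ne v\})\le Q\,\E(v;\{u\ne v\})$$
for every $v\in W^{1,1}_{\mathrm{loc}}(U)$ that equals $u$ outside a compact subset of $U$. If this is required only for $v\ge u$, then $u$ is a \emph{$Q$-quasisuperminimizer}. A $1$-quasiminimizer is called \emph{harmonic}.

The \emph{elliptic Harnack inequality} is the statement that, for some $C_H$, every ball $B$ and every non-negative or non-positive harmonic function $u$ in $2B$ satisfy
\begin{equation*}\label{EHI}\tag*{EHI}
\esup_B|u|\le C_H\einf_B|u|.
\end{equation*}
Chaining balls along geodesics shows that $2B$ may be replaced by $AB$ for any fixed $A>1$.

The \emph{metric doubling condition} MD is the statement that the cardinality of an $(r/2)$-separated subset of a ball of radius $r$ is uniformly bounded. By a \emph{$\rho$-net} of a set we mean a maximal $\rho$-separated subset. Under MD, for each fixed $\Lambda$, a $\rho$-net of a subset of a ball of radius $\Lambda\rho$ has bounded cardinality, and balls of radius $\Lambda\rho$ with $\rho$-separated centers have bounded overlap.

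Let $S$ be measurable, let $K\subseteq U$ be concentric balls, and let $t>0$. The \emph{outward} and \emph{inward conductances} of $S$ are
\begin{align*}
\Con^+_t(S;K,U)&=\inf\{\E(\varphi;S):\varphi=t\text{ on }S\cap K,\ \varphi=0\text{ on }S\setminus U\},\\
\Con^-_t(S;K,U)&=\inf\{\E(\varphi;S):\varphi=0\text{ on }S\cap K,\ \varphi=t\text{ on }S\setminus U\},
\end{align*}
where $\varphi\in\W$ and $0\le\varphi\le t$. Both the constraints and the energy involve only the set $S$.

The \emph{two-phase inequality} is the statement that, for some $C$ and all balls $B$, all $t>0$ and all $f\in\W$,
\begin{equation*}\label{TP}\tag*{TP}
\Con^+_t(\{f\le0\};B,2B)\wedge\Con^-_t(\{f\ge t\};B,2B)\le C\,\E(f;2B).
\end{equation*}

The \emph{spreading inequality} is the statement that, for some $C$ and all such $B,t,f$,
\begin{equation*}\label{SP}\tag*{SP}
\begin{aligned}
\Con^+_t(\{f\le0\};2B,4B)&\le C\,\E(f;4B)&&\text{if }f\ge t\text{ on }B,\\
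\Con^-_t(\{f\ge t\};2B,4B)&\le C\,\E(f;4B)&&\text{if }f\le0\text{ on }B.
\end{aligned}
\end{equation*}

We can now state our theorem.

\begin{theorem}\label{thm_main}
For any integrand $\Phi$ on $X$, the following are equivalent.
\begin{enumerate}[label=(\alph*),ref=(\alph*)]
\item\label{it_a} \ref{EHI} holds.
\item\label{it_b} MD, \ref{TP} and \ref{SP} hold.
\item\label{it_c} For each $Q\ge1$ there is $C_Q$ such that $\esup_B|u|\le C_Q\einf_B|u|$ for every ball $B$ and every $Q$-quasiminimizer $u$ of constant sign in $2B$.
\end{enumerate}
In \ref{it_a}$\Rightarrow$\ref{it_b} and \ref{it_b}$\Rightarrow$\ref{it_c}, the constants depend only on $p,q,L,Q$ and on the constants in the hypothesis.
\end{theorem}

\begin{remark}\label{rmk_main}
Three examples on $X=\mathbb{R}$ explain the form of the theorem.
\begin{enumerate}[label=(\arabic*)]
\item For $\Phi=\xi_+^2+\xi_-^3$, harmonic functions are affine, so \ref{EHI} holds. Rising by $t$ across a unit interval costs $t^2$, falling costs $t^3$, and a cutoff function has to do both. Thus the conductance between two nearby balls depends on their order, and it need not be comparable to the capacity of a ball. This is why \ref{it_b} is not stated in terms of capacities.
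\item For even $\Phi$, the two signs in \ref{EHI} give the same condition. In general they do not. For $\Phi=e^x\xi_+^2+e^{-x}\xi_-^2$, harmonic functions are concave, so the non-negative ones satisfy the Harnack inequality, whereas the harmonic function $-e^x$ does not. We make no claim about the inequality for one sign alone.
\item The assumption $p>1$ cannot be dropped. Let $\Psi(\xi)=|\xi|\log(1+|\xi|)$. Its harmonic functions are affine. For the comparable function $(1+\mathbf{1}_{\{x<0\}})\Psi(\xi)$, the function equal to $a(x+2)$ for $x\le0$ and to $2a+bx$ for $x\ge0$ is harmonic when $\Psi'(b)=2\Psi'(a)$. Since $b/a\to\infty$ as $a\to\infty$, \ref{EHI} fails.
\end{enumerate}
\end{remark}

Stability is an immediate consequence.

\begin{corollary}\label{cor_stab}
Let $\Phi,\widetilde\Phi$ be integrands on $X$ with $\Lambda^{-1}\Phi\le\widetilde\Phi\le\Lambda\Phi$ for some $\Lambda\ge1$. Then \ref{EHI} holds for $\Phi$ if and only if it holds for $\widetilde\Phi$.
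\end{corollary}

There is also a discrete version. Take an infinite connected graph of bounded degree. A \emph{network} assigns to each ordered pair $v\sim w$ a strictly convex $C^1$ function $\Phi_{vw}:\mathbb{R}\to[0,\infty)$, satisfying (\ref{eq_growth}) with uniform constants, such that $\Phi_{wv}(\xi)=\Phi_{vw}(-\xi)$. It is \emph{controlled} if $\Phi_{vw}(\xi)\le C\Phi_{vw'}(-\xi)$ for all $\xi\in\mathbb{R}$ and all distinct neighbors $w,w'$ of any vertex $v$. A function $u$ on the vertices is harmonic at $v$ if
\begin{equation}\label{eq_Kir}
\sum_{w\sim v}\Phi_{vw}'(u(w)-u(v))=0.
\end{equation}
The network satisfies EHI if $\max_{B(v,r)}|u|\le C\min_{B(v,r)}|u|$ for all vertices $v$, all $r\ge1$, and all $u$ of constant sign that are harmonic at the vertices of $B(v,2r)$.

\begin{corollary}\label{cor_graph}
Let two controlled networks on the same graph satisfy $\Lambda^{-1}\Phi_{vw}\le\widetilde\Phi_{vw}\le\Lambda\Phi_{vw}$ for all $v\sim w$. If one of them satisfies EHI, then so does the other.
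\end{corollary}

\begin{proof}[Proofs of Corollaries \ref{cor_stab} and \ref{cor_graph}]
Condition \ref{it_b} is unchanged by a bounded perturbation, which gives Corollary \ref{cor_stab}. For Corollary \ref{cor_graph}, we check that EHI for a controlled network is equivalent to \ref{EHI} for its cable system. Harmonic functions on the cable system are those that are affine along edges and whose slopes satisfy (\ref{eq_Kir}). So it is enough to show that the cable system always satisfies the Harnack inequality for the pairs $B(z,r)\subseteq B(z,8r)$ with $r\le1/6$; bounded radii then follow by chaining.

Let $u\ge0$ be harmonic in $B(z,8r)$; the other sign is symmetric. If $B(z,2r)$ contains no vertex, then $u$ is affine there and the claim is clear. Otherwise let $v$ be such a vertex, and put $b=u(v)/(6r)$. The outgoing slopes $\sigma_w$ at $v$ are at least $-b$. If $b=0$, they all vanish by (\ref{eq_Kir}). If $\sigma_w\ge b>0$, then
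$$\frac{\Phi_{vw}(\sigma_w)}{\sigma_w}\le\Phi'_{vw}(\sigma_w)\le\sum_{w'\ne w}|\Phi'_{vw'}(-b)|\le C\frac{\Phi_{vw}(b)}{b},$$
and $\sigma_w\le Cb$ by (\ref{eq_growth}). Hence $u(v)/2\le u\le Cu(v)$ on $B(v,3r)\supseteq B(z,r)$.
\end{proof}

\section{Proof}

Constants, including those implicit in $\lesssim$, depend only on $p,q,L,Q$ and on the constants in the conditions being assumed. Since $\nabla f=\nabla g$ on $\{f=g\}$, truncation does not increase energy, and the energies of $f\vee g$ and $f\wedge g$ on $S$ are at most $\E(f;S)+\E(g;S)$. By (\ref{eq_growth}), $\E(\lambda f;S)\le L\lambda^q\E(f;S)$ and $\Con^\pm_{\lambda t}\le L\lambda^q\Con^\pm_t$ for $\lambda\ge1$. If at a.e.\ point of $S$ at most one of $\nabla f_1,\dots,\nabla f_k$ is non-zero, then
\begin{equation}\label{eq_avg}
\E\Big(\frac1k\sum_{l=1}^kf_l;S\Big)\le Lk^{1-p}\max_l\E(f_l;S).
\end{equation}

The conductances $\Con_t^\pm(S;K,U)$ increase with $S$. They depend only on the part of $S$ in an arbitrary neighborhood of $\overline U$, as one sees by multiplying $\varphi$ or $t-\varphi$ by a Lipschitz cutoff. We therefore apply statements about $\W$ also to bounded Sobolev functions defined only near the closures of the balls involved.

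We will often pass to the reversed integrand $\Phi(x,-\xi)$. The energy of $c-f$ for it equals the energy of $f$ for $\Phi$. Reversal therefore exchanges $\Con^+$ and $\Con^-$, preserves \ref{EHI}, \ref{TP} and \ref{SP}, and takes a quasiminimizer $u$ to the quasiminimizer $c-u$. Each statement below thus has a \emph{reversed form}.

\begin{lemma}\label{lem_cpt}
Let $t>0$.
\begin{enumerate}[label=(\roman*)]
\item Let $D$ be bounded and open, and let $f\in\W$ with $0\le f\le t$ and $\E(f;D)<\infty$. There is $h\in\W$, harmonic in $D$, with $0\le h\le t$, $h=f$ outside $D$, and $\E(h;D)\le\E(f;D)$. We call $h$ a replacement of $f$ in $D$.
\item If $K_0,K_1$ are subsets of positive measure of a ball $B$, then the infimum of $\E(f;B)$ over all $f$ with $f=0$ on $K_0$ and $f=t$ on $K_1$ is positive.
\end{enumerate}
In particular, $0<\Con^\pm_t(X;B,\lambda B)<\infty$ for every ball $B$ and $\lambda>1$.
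\end{lemma}

\begin{proof}
We have $T\int_S|\nabla f|\le\E(f;S)+\int_Sb_T$ for all $T$ and $S$. So the gradients of a sequence of bounded energy on a bounded open set are equi-integrable there. If the functions take values in $[0,t]$, a subsequence converges weakly in $W^{1,1}$. The energy is weakly lower semicontinuous by convexity, and the constraints pass to the limit. For (i), minimize $\E(h;D)$ under the stated constraints; by truncation, a minimizer is harmonic. For (ii), a zero infimum would give a function with zero gradient on the connected set $B$ taking both values $0$ and $t$. The last assertion follows from (ii) and (\ref{eq_loc}), since $X$ is unbounded.
\end{proof}

The implication \ref{it_c}$\Rightarrow$\ref{it_a} is trivial, so two steps remain. The first is \ref{it_a}$\Rightarrow$\ref{it_b}. It rests on the following estimate, in which $f$ is large near one boundary point of a ball.

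\begin{lemma}\label{lem_pole}
Assume \ref{EHI}. Let $\delta\in(0,1/2]$, $R=d(x,y)>0$, and let $f\in\W$ satisfy $f\ge t>0$ on $B(x,\delta R)$. Then
$$\Con^+_t\big(\{f\le0\};B(y,(1-\delta)R),B(y,R)\big)\le C_\delta\,\E(f;B(y,R)).$$
\end{lemma}

\begin{proof}
We may assume that $0\le f\le t$ and $e=\E(f;B(y,R))<\infty$. Put $S=\{f=0\}$ and
$$g(z)=d(x,z)+2(R-d(y,z)),\qquad D(a,\rho)=B(y,\rho)\cap\{g>a\}.$$
The function $g$ is $3$-Lipschitz, and it increases at rate at least $1$ along any geodesic running towards $y$. Let $0<\eta\le R$ and $z\in D(a+\eta,\rho-\eta)$. If $z_\sigma$ is the point at distance $\sigma$ from $z$ on a geodesic to $y$, then $B(z_\sigma,(\eta+\sigma)/3)\subseteq D(a,\rho)$. So $z$ is joined to $y$ by a Harnack chain of $\lesssim\log(2R/\eta)$ balls. Hence there is $\gamma>0$ such that every harmonic $h\ge0$ in $D(a,\rho)$ satisfies
\begin{equation}\label{eq_chain}
\esup_{D(a+\eta,\rho-\eta)}h\le(2R/\eta)^\gamma\einf_{D(a+\eta,\rho-\eta)}h.
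\end{equation}

Fix an integer $k\ge4$ with $2^qL^2k^{1-p}\le1/2$. Define
$$\eta_j=\frac{\delta R}{4k(j+1)^2},\quad a_0=\delta R,\quad a_{j+1}=a_j-k\eta_j,\quad\rho_0=R,\quad\rho_{j+1}=\rho_j-\eta_j.$$
Then $a_j>\delta R/2$ and $\rho_j>(1-\delta/8)R$. We try to construct $f_j\in\W$ with $0\le f_j\le t$ and
\begin{equation}\label{eq_ind}
\begin{gathered}
f_j=0\text{ on }B(y,\rho_j)\cap S,\qquad f_j=t\text{ on }B(y,\rho_j)\cap\{g\le a_j\},\\
\E(f_j;B(y,\rho_j))\le2^{-j}e.
\end{gathered}
\end{equation}
Since $B(y,R)\cap\{g\le a_0\}\subseteq B(x,\delta R)$, we can take $f_0=f$, and $g>a_0$ on $S\cap B(y,R)$. Given $f_j$, for $1\le i\le k$ let $h_i$ be a replacement of $f_j$ in $D_i=D(a_j-i\eta_j,\rho_j)$, and put
$$D_i'=D(a_j-(i-1)\eta_j,\rho_{j+1})\supseteq B(y,(1-\delta)R).$$

Suppose that $\esup_{D_i'}h_i>t/2$ for some $i$. By (\ref{eq_chain}), $\lambda h_i\ge t$ on $D_i'$, where $\lambda=2(2R/\eta_j)^\gamma$. The function $(\lambda(h_i-f_j)_+)\wedge t$ vanishes outside $D_i$ and equals $(\lambda h_i)\wedge t$ on $S\cap D_i$. It is therefore admissible for the conductance in the lemma, and its energy on $S$ is at most $L\lambda^q2^{-j}e$. As $\lambda$ grows only polynomially in $j$, this is at most $C_\delta e$, and we are done.

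Otherwise $h_i\le t/2$ on $D_i'$ for all $i$. Inside $B(y,\rho_{j+1})$, the function $(2h_i-t)_+$ then equals $t$ on $\{g\le a_j-i\eta_j\}$ and $0$ on $\{g>a_j-(i-1)\eta_j\}$. By (\ref{eq_avg}) and the choice of $k$,
$$f_{j+1}=\frac1k\sum_{i=1}^k(2h_i-t)_+$$
satisfies (\ref{eq_ind}) with $j+1$ in place of $j$. It also vanishes on $B(y,(1-\delta)R)$.

This second case cannot occur for every $j$. Indeed, all $f_j$ equal $t$ on the open set $B(y,(1-\delta/8)R)\cap\{g<\delta R/2\}$, which contains the point at distance $\delta R/7$ from $x$ on a geodesic to $y$. Their energies on $B(y,(1-\delta/8)R)$ would tend to zero, contrary to Lemma \ref{lem_cpt}(ii).
\end{proof}

\begin{proposition}\label{prop_nec}
\ref{EHI} implies MD, \ref{TP} and \ref{SP}.
\end{proposition}

\begin{proof}
We begin with \ref{TP}. We may assume that $0\le f\le t$ and $\E(f;2B)<\infty$. Let $h$ be a replacement of $f$ in $2B$. If $h\le t/2$ on $B$, then $(2h-t)_+$ is admissible for $\Con^-_t(\{f\ge t\};B,2B)$. If not, then by \ref{EHI} the function $(2C_Hh)\wedge t$ is admissible for $\Con^+_t(\{f\le0\};B,2B)$. In both cases the energy on the relevant set is $\lesssim\E(f;2B)$.

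Next we prove MD. Take a finite $(r/2)$-separated subset of $B(y,r)$, and put $\rho=r/100$. At most one of its points lies in $B(y,r/4)$. So it suffices to bound the number $N$ of its points $x_i$ with $d(y,x_i)\in[\ell,\ell+\rho)$, for a given $\ell\in[r/4,r)$. Let $\gamma_i$ be a unit speed geodesic from $y$ to $x_i$, and put
$$c_i(s)=\sum_{\pm}\Con^\pm_1\big(X;B(\gamma_i(s),3\rho),B(\gamma_i(s),7\rho)\big)\in(0,\infty).$$
We claim that if $\{s,s'\}=\{\ell-2\rho,\ell-7\rho\}$, in either order, then for each $j$,
\begin{equation}\label{eq_MD}
\sum_{i\ne j}c_i(s')\lesssim c_j(s).
\end{equation}
This gives $(N-1)\min_ic_i(s')\lesssim\min_ic_i(s)$. Using both orders, we get $N\lesssim1$.

To prove the claim, put $Y=X\setminus B(\gamma_j(s),7\rho)$. For $|\sigma-s|\le2\rho$, the ball $B(\gamma_j(s),3\rho)$ contains $B(\gamma_j(\sigma),\rho)$. Apply Lemma \ref{lem_pole} and its reversed form, with $x=\gamma_j(\sigma)$ and $\delta=1/100$, to nearly optimal functions for $c_j(s)$. We obtain $\varphi^\pm_\sigma$ with values in $[0,1]$ and $\E(\varphi_\sigma^\pm;Y)\lesssim c_j(s)$ such that, on $Y$,
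$$(\varphi_\sigma^+,\varphi_\sigma^-)=(1,0)\text{ in }B(y,\sigma-\rho),\qquad(\varphi_\sigma^+,\varphi_\sigma^-)=(0,1)\text{ outside }B(y,\sigma).$$
If $s'<s$, let $\tau=d(y,\cdot)-s$, $\alpha=\varphi^+_{s-\rho}$ and $\beta=\varphi^-_{s+\rho}$. If $s'>s$, let $\tau=s-d(y,\cdot)$, $\alpha=\varphi^-_{s+2\rho}$ and $\beta=\varphi^+_s$. In both cases we have, on $Y$,
$$\alpha=\begin{cases}1&\text{if }\tau<-2\rho,\\0&\text{if }\tau>-\rho,\end{cases}\qquad\beta=\begin{cases}0&\text{if }\tau<0,\\1&\text{if }\tau>\rho.\end{cases}$$

For $i\ne j$, let $z_i=\gamma_i(s')$, so that $\tau(z_i)=-5\rho$. The balls $B(z_i,8\rho)$ are disjoint and lie in $Y$. The point of $\gamma_i$ with $\tau=2\rho$ is at distance $7\rho$ from $z_i$, and $\beta=1$ within distance $\rho$ of it. By Lemma \ref{lem_pole} with $\delta=1/7$,
$$\Con_1^+\big(\{\beta=0\};B(z_i,6\rho),B(z_i,7\rho)\big)\lesssim\E(\beta;B(z_i,7\rho)).$$
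Let $\psi$ be admissible here. Inside $B(z_i,8\rho)$, the function $\alpha$ vanishes wherever $\beta\ne0$. So there $\alpha\wedge\psi$ equals $1$ on $B(z_i,3\rho)$, and it vanishes both on $\{\beta\ne0\}$ and outside $B(z_i,7\rho)$. Extending it by zero, we get
$$\Con_1^+\big(X;B(z_i,3\rho),B(z_i,7\rho)\big)\lesssim\E(\alpha;B(z_i,7\rho))+\E(\beta;B(z_i,7\rho)).$$
The sum of the right-hand sides over $i\ne j$ is $\lesssim c_j(s)$. Reversal leaves $c_j(s)$ unchanged and gives the same bound for $\Con^-_1$. This proves (\ref{eq_MD}).

Finally we prove \ref{SP}. Let $f\ge t$ on $B=B(x,r)$. For each $y$ in an $(r/2)$-net of $2B\setminus B$, apply Lemma \ref{lem_pole} with $\delta=1/2$. Here $R=d(x,y)\in[r,2r)$, so $B(x,R/2)\subseteq B$, $B(y,R/2)\supseteq B(y,r/2)$ and $B(y,R)\subseteq4B$. By MD the net has bounded cardinality. Taking the maximum of the resulting admissible functions gives the first line of \ref{SP}. The second line is its reversed form.
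\end{proof}

The second step is \ref{it_b}$\Rightarrow$\ref{it_c}. \emph{From now on we assume MD, \ref{TP} and \ref{SP}, and fix $Q$.} If $u\ge0$ is a quasisuperminimizer in a neighborhood of $\overline U$, then
\begin{equation}\label{eq_Cac}
\E(u\wedge t;K)\le Q\,\Con^+_t(\{u<t\};K,U).
\end{equation}
To see this Caccioppoli inequality, compare $u$ with $u\vee\varphi$ for an admissible $\varphi$, and note that $\{u<t\}\cap K\subseteq\{u<\varphi\}\subseteq\{u<t\}\cap U$.

We need two ways of building test functions. Call balls $B_1,\dots,B_n$ a \emph{chain} if $B_{i+1}\subseteq2B_i$ for each $i<n$.

\begin{lemma}\label{lem_spread}
Let $B_1,\dots,B_n$ be a chain, and let $U\supseteq\bigcup_i4B_i$ be open. If $f\in\W$, $0\le f\le t$ and $f=t$ on $B_1$, then there is $g\in\W$ with $0\le g\le t$ such that
$$g=t\text{ on }2B_n,\qquad g=0\text{ on }\{f=0\}\setminus\bigcup_i4B_i,\qquad\E(g;U)\le C^n\E(f;U).$$
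The same holds with the values $0$ and $t$ exchanged.
\end{lemma}

\begin{proof}
By induction and reversal, it suffices to treat the first statement for $n=1$. If $\E(f;4B_1)=0$, take $g=f$. Otherwise let $S=\{f\le t/2\}$. By \ref{SP} for $2f-t$, there is $\varphi$ admissible for $\Con^+_t(S;2B_1,4B_1)$ with $\E(\varphi;S)\lesssim\E(f;4B_1)$. Take $g=\varphi\vee((2f)\wedge t)$, which equals $t$ outside $S$.
\end{proof}

\begin{lemma}\label{lem_shell}
Let $s,\rho>0$, let $k\ge1$ be an integer, and let $\nu$ be a Borel measure. Suppose that $\Con^+_t(S;B',2B')\le\nu(3B')$ for all balls $B'$ of radius $\rho$ centered in $B(x,s+3(k-1)\rho)$. Then
$$\Con^+_t\big(S;B(x,s),B(x,s+3k\rho)\big)\lesssim k^{1-p}\nu(B(x,s+3k\rho)).$$
\end{lemma}

\begin{proof}
Let $\{z_i\}$ be a $\rho$-net of $B(x,s+3(k-1)\rho)$, and let $\varphi_i$ be admissible for the conductance associated with $B(z_i,\rho)$. Put $s_l=s+3l\rho$ and $\psi_l=\max\{\varphi_i:z_i\in B(x,s_l+\rho)\}$ for $0\le l<k$. On $S$, the function $\psi_l$ equals $t$ in $B(x,s_l)$ and $0$ outside $B(x,s_{l+1})$. By (\ref{eq_avg}), the average of the $\psi_l$ has energy at most $Lk^{1-p}\sum_i\E(\varphi_i;S)$ on $S$. Take the infimum over the $\varphi_i$, and use the bounded overlap of the balls $B(z_i,3\rho)$.
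\end{proof}

The next result plays the role of De Giorgi's lemma. For a quasisuperminimizer, the mere presence of low values has the same effect as a whole ball of low values has in \ref{SP}.

\begin{lemma}\label{lem_DG}
Let $B=B(x,r)$, and let $u\ge0$ be a quasisuperminimizer in $17B$ with $m(\{u<t\}\cap B)>0$. Then
$$\Con^-_t(\{u\ge2t\};B,16B)\lesssim\E(u\wedge2t;16B).$$
\end{lemma}

\begin{proof}
Let $\Theta$ be the left-hand side. We may assume that $\Theta>0$, and then $\{u\ge2t\}\cap B$ has positive measure. Put
$$r_j=8(1+2^{-j})r,\quad t_j=(1+2^{-j})t,\quad t_j'=\frac{t_j+t_{j+1}}2,\quad e_j=\E(u\wedge t_j;B(x,r_j)).$$
We claim that there are $c_1,C_1,\kappa>0$ such that, for all integers $j\ge0$ and $k\ge1$,
\begin{equation}\label{eq_rec}
2^{jq}(2^jk)^\kappa e_j\le c_1\Theta\quad\Rightarrow\quad e_{j+1}\le C_12^{jq}k^{1-p}e_j.
\end{equation}

Let $\rho=2^{-j}r/k$ and $B'=B(z,\rho)$, where $z\in B(x,r_{j+1}+3(k-1)\rho)$. Then $d(x,z)+4\rho\le r_j$. Move the center from $z$ to $x$ along a geodesic, using the radius $\rho+\sigma/4$ after a distance $\sigma$, in steps of half the current radius; the last step may be shorter. Once at $x$, double the radius for as long as it is less than $r$. This gives a chain of length $\lesssim1+\log(r/\rho)$ from $B'$ to a ball containing $B$, all of whose fourfold dilates lie in $B(x,r_j)$.

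Let $\varphi$ be admissible for $\Con^-_t(\{u\ge t_j'\};B',2B')$. The function $\varphi\wedge\big(2^{j+2}(u-t_j')_+\big)$ vanishes on $B'$ and on $\{u<t_j'\}$, and it equals $t$ on $\{u\ge t_j\}\setminus2B'$. Spreading its zero values along the chain by Lemma \ref{lem_spread}, we obtain a function admissible for $\Theta$ which equals $t$ on $\{u\ge2t\}\setminus B(x,r_j)$. Hence, for some $\kappa>0$,
\begin{equation}\label{eq_Theta}
\Theta\lesssim(2^jk)^\kappa\Big(\Con^-_t(\{u\ge t_j'\};B',2B')+2^{jq}e_j\Big).
\end{equation}
On the other hand, \ref{TP} for $\big(2^{j+2}(u-t_{j+1})_+\big)\wedge t$ gives
\begin{equation}\label{eq_min}
\Con^+_t(\{u\le t_{j+1}\};B',2B')\wedge\Con^-_t(\{u\ge t_j'\};B',2B')\le C2^{jq}\E(u\wedge t_j;2B').
\end{equation}
If $c_1$ is small and the hypothesis of (\ref{eq_rec}) holds, then by (\ref{eq_Theta}) the second conductance in (\ref{eq_min}) exceeds $C2^{jq}e_j$. So (\ref{eq_min}) bounds the first one, for every such $B'$. Now Lemma \ref{lem_shell} with $s=r_{j+1}$, followed by (\ref{eq_Cac}) at the level $t_{j+1}\le2t$, proves (\ref{eq_rec}).

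Choose an integer $M$ such that $k_j=M^{j+1}$ satisfies $C_12^{jq}k_j^{1-p}\le2^{-j-1}$ for all $j\ge0$. Let
$$\varepsilon=c_1\inf_{j\ge0}2^{j(j+1)/2}\,2^{-jq}(2^jk_j)^{-\kappa}>0.$$
If $e_0\le\varepsilon\Theta$, then (\ref{eq_rec}) gives $e_j\le2^{-j(j+1)/2}e_0$ by induction, so $u\wedge t$ is constant on $8B$. This is impossible, because $\{u<t\}$ and $\{u\ge2t\}$ both have positive measure in $B$. Hence $\Theta<e_0/\varepsilon$.
\end{proof}

We now prove the expansion of positivity. As Remark \ref{rmk_main}(1) shows, the energies on two sides of a ball may be of different orders, so the proof begins by discarding all sides but one.

\begin{proposition}\label{prop_exp}
There are $A_1>2$ and $c>0$ with the following property. If $u\ge0$ is a quasisuperminimizer in $A_1B$ and $u\ge t>0$ on $B$, then $u\ge ct$ on $2B$.
\end{proposition}

\begin{proof}
Let $B=B(x,r)$. For a function $v$, write $v_*(z)=\lim_{\rho\downarrow0}\einf_{B(z,\rho)}v$; then $v_*\le v$ a.e. It suffices to fix $x_0\in2B\setminus B$ and show that $u_*(x_0)\ge ct$.

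\emph{Choice of a side.} For $n\ge1$, let $\Omega_n$ be the component of $x_0$ in the open set $\{4^{-n}r<d(x,\cdot)<10^nr\}$. Let $\Sigma=\{d(x,\cdot)=r\}$. The non-empty sets $\Omega_n\cap\Sigma$ increase with $n$. If $z\in\Omega_n\cap\Sigma$, then $B(z,r/2)\subseteq\Omega_n$, so $\Omega_n\cap\Sigma$ is determined by its intersection with a fixed $(r/2)$-net of $\Sigma$. By MD, there are a constant $n_0$ and some $n\le n_0$ with $\Omega_n\cap\Sigma=\Omega_{n+1}\cap\Sigma$. Take $A_1=10^{n_0+1}$, and put
$$R=10^nr,\quad\rho=4^{-n}r/8,\quad\Omega=\Omega_{n+1},\quad P=B(x,4\rho),\quad G=B(x_0,\rho).$$
Then $R/\rho\lesssim1$, $16G\subseteq4B\setminus P$, and $\partial\Omega\cap B(x,10R)\subseteq P$.

On $B(x,10R)$, let $w=u\wedge t$ in $\Omega$ and $w=t$ elsewhere. As $w=t$ on $B$, this is a Sobolev function. It is a $Q$-quasisuperminimizer: given a competitor $v\ge w$, test $u$ with the function equal to $u\vee(v\wedge t)$ in $\Omega$ and to $u$ elsewhere. For $s>0$ define
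$$\Theta_s=\inf\{\E(f;B(x,2R)):f\in\W,\ 0\le f\le s,\ f=s\text{ on }P,\ f=0\text{ on }G\}.$$
By Lemma \ref{lem_cpt} and (\ref{eq_loc}), $0<\Theta_s<\infty$. We claim that
\begin{equation}\label{eq_upper}
\E(w\wedge2s;B(x,4R))\lesssim\Theta_s\quad\text{whenever }2s\le t.
\end{equation}

Let $f$ be nearly optimal for $\Theta_s$, and let $z$ belong to a $\rho$-net of $\Omega\cap\Sigma=\Omega_n\cap\Sigma$. Since $\Omega_n$ is connected, $x_0$ and $z$ are joined by a finite sequence in $\Omega_n$ with steps at most $\rho$. By MD, a shortest such sequence has bounded length. The balls of radius $\rho$ about its points form a chain whose fourfold dilates lie in $B(x,2R)\setminus P$. Spread the zero values of $f$ along each of these chains by Lemma \ref{lem_spread}, and take the minimum over the net. We obtain $g$ with $\E(g;B(x,2R))\lesssim\Theta_s$, which equals $s$ on $P$ and vanishes near $\Omega\cap\Sigma$.

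The function on $B(x,10R)$ equal to $g$ in $\Omega\cap B$, to $0$ in $\Omega\setminus B$, and to $s$ outside $\Omega$ is therefore a Sobolev function of energy $\lesssim\Theta_s$. Spreading its value $s$ along concentric balls from $P$ to $B(x,2R)$, we get
$$\Con^+_s\big(\Omega\setminus B;B(x,4R),B(x,8R)\big)\lesssim\Theta_s.$$
Since $\{w<2s\}\subseteq\Omega\setminus B$ up to a null set, (\ref{eq_upper}) follows from (\ref{eq_Cac}).

\emph{Choice of a level.} Let $k$ be a large integer, to be fixed below. Put $\lambda_l=32^{-l}r/2$ for $1\le l\le k$, and $\eta=\lambda_k/2$. Cover $B(x,3R)$ by $N$ balls of radius $\eta/2$, where $N$ is bounded in terms of $k$. Let $Z(s)=\{z\in B(x,3R):w_*(z)<s\}$. Suppose that
\begin{equation}\label{eq_contra}
w_*(x_0)<2^{-N}t.
\end{equation}
For $j=0,\dots,N$, consider the family of covering balls that meet $Z(2^{-j}t)$. These $N+1$ families are non-empty and decreasing, so two consecutive ones coincide. Thus there is $s\le t/2$ such that $x_0\in Z:=Z(s)$ and each point of $Z(2s)$ is at distance less than $\eta$ from $Z$. With $H=\{w\ge2s\}$, this gives
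\begin{equation}\label{eq_thin}
d(\cdot,Z)<\eta\quad\text{on }B(x,3R)\setminus H.
\end{equation}

\emph{Averaging.} Fix $l$, and apply Lemma \ref{lem_DG} to $w$ at the level $s$ in the balls $B(z,2\lambda_l)$, where $z$ runs over a $\lambda_l$-net of $Z$. Let $f_l$ be the minimum of nearly optimal functions for the resulting conductances. On $H$, we have $f_l=0$ where $d(\cdot,Z)<\lambda_l$, and $f_l=s$ where $d(\cdot,Z)\ge32\lambda_l$. By bounded overlap and (\ref{eq_upper}), $\E(f_l;H)\lesssim\Theta_s$, uniformly in $l$.

Multiply the average of $f_1,\dots,f_k$ by the Lipschitz function $(d(\cdot,Z)/\eta-1)_+\wedge1$, and call the result $F$. The multiplication changes nothing on $H$, and by (\ref{eq_thin}), $F=0$ on $B(x,3R)\setminus H$. Since $Z\cap B=\emptyset$ and $w=t$ on $B$, we have $F=s$ on $P$. The layers $\{\lambda_l\le d(\cdot,Z)<32\lambda_l\}$ are disjoint, so (\ref{eq_avg}) yields
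\begin{equation}\label{eq_F}
\E(F;B(x,3R))\lesssim k^{1-p}\Theta_s.
\end{equation}

Spreading the value $s$ of $F$ along concentric balls from $P$ to $2B$, we get $\Con^+_s(\{w<2s\};4B,8B)\lesssim k^{1-p}\Theta_s$. By (\ref{eq_Cac}), $\E(w\wedge2s;4B)\lesssim k^{1-p}\Theta_s$. As $x_0\in Z$, Lemma \ref{lem_DG} applies in $G$. It gives $\varphi$ admissible for $\Con^-_s(H;G,16G)$ with $\E(\varphi;H)\lesssim k^{1-p}\Theta_s$. The function $F\wedge\varphi$ equals $s$ on $P$, and it vanishes on $G$ and on $B(x,3R)\setminus H$. Together with (\ref{eq_F}), this shows that
$$\Theta_s\le Ck^{1-p}\Theta_s,$$
with $C$ independent of $k$. Fix $k$ with $Ck^{1-p}<1$. Then (\ref{eq_contra}) is false, and $u_*(x_0)\ge w_*(x_0)\ge2^{-N}t$.
\end{proof}

Let $A_2=3A_1+2$. Iterating Proposition \ref{prop_exp} until the radius is at least $3r$, we find $c,\gamma>0$ such that every quasisuperminimizer $u\ge0$ in $A_2B$, where $B=B(x,r)$, satisfies
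\begin{equation}\label{eq_poly}
\einf_Bu\ge c\Big(\frac\rho r\Big)^\gamma\einf_{B(z,\rho)}u\quad\text{for all }z\in2B,\ 0<\rho\le r.
\end{equation}
To use this, we need a ball on which $u$ stays away from one end of its range.

\begin{proposition}\label{prop_osc}
There is $\theta\in(0,1)$ such that $\eosc_Bu\le\theta\eosc_{A_2B}u$ for every ball $B$ and every quasiminimizer $u$ in $A_2B$.
\end{proposition}

\begin{proof}
Let $B=B(x,r)$. We may assume that $0\le u\le5t$ on $A_2B$, where $5t\in(0,\infty)$ is the oscillation. Let $k$ be a large integer, $\rho=r/(3k)$ and $\sigma=\rho/100$. Suppose that $\{u<t\}$ and $\{u>4t\}$ both have positive measure in every ball $B''$ of radius $\sigma$ centered in $2B$. Lemma \ref{lem_DG} for $u$, and its reversed form for $5t-u$, give
\begin{equation}\label{eq_both}
\Con^-_t(\{u\ge2t\};B'',16B'')+\Con^+_t(\{u\le3t\};B'',16B'')\lesssim\E(u;16B'').
\end{equation}

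Let $B'$ be a ball of radius $\rho$ centered in $B(x,2r-3\rho)$. Let $\varphi$ be the maximum of admissible functions for the second conductance in (\ref{eq_both}), as the center of $B''$ runs over a $\sigma$-net of $B'$. Let $\psi$ be the minimum of admissible functions for the first one, over a $\sigma$-net of $2.1B'\setminus1.9B'$. Then
\begin{align*}
\text{on }\{u\le3t\}:&\quad\varphi=t\text{ in }B',\qquad\varphi=0\text{ outside }1.2B',\\
\text{on }\{u\ge2t\}:&\quad\psi=t\text{ in }1.7B',\quad\psi=0\text{ in }2.1B'\setminus1.9B'.
\end{align*}
Put $\chi=(u-2t)_+\wedge t$. Both $\chi\vee\varphi$ and $\chi\wedge\psi$ equal $\chi$ on $1.7B'\setminus1.2B'$, and $\chi\wedge\psi=0$ on $2.1B'\setminus1.9B'$. So the function equal to $\chi\vee\varphi$ in $1.5B'$, to $\chi\wedge\psi$ in $2B'\setminus1.5B'$, and to $0$ elsewhere belongs to $\W$. It equals $t$ on $B'$, and its energy is at most
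$$\E(u;2B')+\E(\varphi;\{u\le3t\})+\E(\psi;\{u\ge2t\}).$$
By (\ref{eq_both}) and MD, $\Con^+_t(X;B',2B')\lesssim\E(u;3B')$. Applying in turn Lemma \ref{lem_shell}, (\ref{eq_Cac}) and Lemma \ref{lem_spread}, we obtain
$$\Con^+_t(X;B,2B)\lesssim k^{1-p}\E(u;2B)\lesssim k^{1-p}\Con^+_t(X;2B,4B)\lesssim k^{1-p}\Con^+_t(X;B,2B).$$
For a large fixed $k$, this contradicts Lemma \ref{lem_cpt}.

Hence $u\ge t$ or $5t-u\ge t$ on some ball of radius $\sigma$ centered in $2B$. By (\ref{eq_poly}) or its reversed form, $u\ge c't$ or $5t-u\ge c't$ on $B$, for a constant $c'>0$.
\end{proof}

It remains to combine (\ref{eq_poly}) with Proposition \ref{prop_osc}.

\begin{proof}[Proof of Theorem \ref{thm_main}]
In view of Proposition \ref{prop_nec}, only \ref{it_b}$\Rightarrow$\ref{it_c} is left. By reversal and chaining, it suffices to treat a quasiminimizer $u\ge0$ in $A_2B$, where $B=B(x,r)$. By Proposition \ref{prop_osc}, we may take $u$ continuous. We may also assume that $\sup_Bu>0$.

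With $\gamma$ as in (\ref{eq_poly}), let $z$ maximize $(2r-d(x,\cdot))^\gamma u$ over $\overline{2B}$, and put $\delta=2r-d(x,z)>0$. Then
$$\delta^\gamma u(z)\ge r^\gamma\sup_Bu,\qquad0\le u\le2^\gamma u(z)\text{ on }B(z,\delta/2).$$
Choose $n$ with $2^\gamma\theta^n\le1/2$, and let $\rho=A_2^{-n}\delta/2$. By Proposition \ref{prop_osc}, $u\ge u(z)/2$ on $B(z,\rho)$. Now (\ref{eq_poly}) gives
$$\inf_Bu\gtrsim\Big(\frac\delta r\Big)^\gamma u(z)\ge\sup_Bu.$$
This is \ref{it_c}.
\end{proof}

\end{document}
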